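\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\g{\mathfrak{g}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fl{\mathfrak{l}}
\newcommand\fs{\mathfrak{s}}
\newcommand\fu{\mathfrak{u}}
\newcommand\calC{\mathcal{C}}
\newcommand\calF{\mathcal{F}}
\newcommand\calH{\mathcal{H}}
\newcommand\eps{\varepsilon}
\newcommand\bs{\backslash}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\title{On limit multiplicities for non-uniform lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a non-uniform irreducible arithmetic lattice in a semisimple Lie group $G$. We show that the multiplicity of an irreducible representation in $L^2(\Gamma\bs G)$ is its formal degree times the covolume, up to a small multiple of the covolume and a bounded multiple of the volume of the thin part. Consequently, the limit multiplicity formula of DeGeorge and Wallach holds along every Benjamini--Schramm convergent sequence of such lattices. This includes every sequence of pairwise non-conjugate congruence lattices of this kind, commensurable or not. The proof is geometric and avoids Arthur's trace formula.
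\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a connected semisimple Lie group with trivial center and without compact factors. For a lattice $\Gamma<G$ and an irreducible unitary representation $\pi$ of $G$, put $m(\pi,\Gamma)=\dim\Hom_G(\pi,L^2(\Gamma\bs G))$. Let $d(\pi)$ be the formal degree of $\pi$ if $\pi$ is in the discrete series, and $0$ otherwise. Many sequences of lattices are known to satisfy the \emph{limit multiplicity formula}
\begin{equation}\label{eq:lm}
  \lim_{j\to\infty}\frac{m(\pi,\Gamma_j)}{\vol(\Gamma_j\bs G)}=d(\pi)\qquad\text{for every }\pi .
\end{equation}
DeGeorge and Wallach proved it for towers of normal subgroups in a uniform lattice \cite{DW}. Cusp forms for towers in a non-uniform arithmetic lattice were studied by Clozel \cite{Cl}, Rohlfs and Speh \cite{RS}, and Savin \cite{Sav}. Finis, Lapid and M\"uller \cite{FLM,FL} proved a stronger statement for the congruence subgroups of a fixed group. Their result is subject to two hypotheses on intertwining operators, which have been verified for $\mathrm{SL}_n$ and some other families. Non-uniform lattices in varying commensurability classes were treated in type $A_1$ by Raimbault \cite{Rai} and Matz \cite{Matz}.

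These sequences have a geometric feature in common. Let $X=G/K$ be the symmetric space and $M=\Gamma\bs X$. The \emph{$R$-thin part} $M_{\le R}$ is the image of the set of points that some non-trivial element of $\Gamma$ moves by at most $R$. A sequence $M_j=\Gamma_j\bs X$ \emph{Benjamini--Schramm converges} to $X$ if
\[
  \vol\big((M_j)_{\le R}\big)/\vol(M_j)\to0\qquad\text{for every }R.
\]
This condition implies \eqref{eq:lm} for uniformly discrete sequences \cite{7s}, which necessarily consist of uniform lattices. Fr\k{a}czyk \cite{Fr} and Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} went on to treat uniform arithmetic lattices without assuming uniform discreteness. The paper \cite{FHR} proves Benjamini--Schramm convergence for non-uniform congruence lattices as well, but leaves their limit multiplicities open (see \cite[\S1.2]{FHR}). We settle this case by means of an inequality for a single lattice.

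\begin{thm}\label{thm:main}
Let $\pi$ be an irreducible unitary representation of $G$, and let $\delta>0$. There are constants $R$ and $C$, depending only on $G$, $\pi$ and $\delta$, such that every non-uniform irreducible arithmetic lattice $\Gamma<G$ satisfies
\[
  \big|\,m(\pi,\Gamma)-d(\pi)\vol(M)\,\big|\;\le\;\delta\vol(M)+C\vol(M_{\le R}).
\]
In particular, $m(\pi,\Gamma)\le c\cdot\vol(M)$ with $c=c(G,\pi)$.
\end{thm}

\begin{thm}\label{thm:limit}
Let $\Gamma_j$ be non-uniform irreducible arithmetic lattices in $G$. If $\Gamma_j\bs X$ Benjamini--Schramm converges to $X$, then \eqref{eq:lm} holds. In particular, \eqref{eq:lm}  holds if the $\Gamma_j$ are pairwise non-conjugate and either
\begin{enumerate}
\item they are congruence lattices, or
\item $G$ has real rank at least $2$ and Kazhdan's property \textup{(T)}.
\end{enumerate}
\end{thm}

The lattices may have torsion, and in higher rank arithmeticity is automatic. The multiplicities include the residual spectrum. Both theorems also hold for cuspidal multiplicities, because a discrete series representation can occur in $L^2(\Gamma\bs G)$ only in the cuspidal part \cite{Wa}.

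The thin part cannot be left out of Theorem \ref{thm:main}. The maps $z\mapsto z^j$ give covers of the thrice-punctured sphere of genus zero and unbounded area. The corresponding subgroups of $\mathrm{PSL}_2(\mathbb Z)$ have no cusp forms of weight $2$, although the discrete series of that weight has positive formal degree.

\medskip
Our method comes from Samet's bound on the number of maximal finite subgroups of a lattice \cite[\S3.2 and \S4]{Sam}, which develops an argument of Gromov \cite[\S12]{BGS}. Samet pushes points away from singular submanifolds along geodesic rays, and stops while the isometries defining these submanifolds are still short. The Margulis Lemma then limits the number of points that can land in one place. Since the landing points lie in the thin part, the count is bounded by the volume of the thin part, and Benjamini--Schramm convergence makes it sublinear.

We apply this idea to the cusps. The quantity to be bounded is the integral of the number of short elements of $\Gamma$, and singular submanifolds are replaced by points at infinity. A push loses short elements but gains volume. The gain is the larger of the two, unless the short elements fill out the unipotent radical of a rational parabolic subgroup. Where they do, an automorphic form is close to its constant term, and we control it by an ordinary differential equation instead. The counting estimate is proved in section \ref{sec:count} and applied in section \ref{sec:proofs}.

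\medskip
The same estimate controls many eigenvalues at once. Let $\mu$ be the spectral density of the Laplacian of $X$, so that the kernel of $h(\Delta)$ equals $\int h\,d\mu$ on the diagonal. In section \ref{sec:eigen} we prove the following counterpart, for varying lattices, of Donnelly's upper bound in Weyl's law \cite{Do}.

\begin{thm}\label{thm:eigen}
For every compact interval $J$ and every $\delta>0$ there are $R$ and $C$ with the following property. If $\Gamma<G$ is a non-uniform irreducible arithmetic lattice, then the number of cuspidal eigenvalues of $M$ in $J$, counted with multiplicity, is at most
\[
  (\mu(J)+\delta)\vol(M)+C\vol(M_{\le R}).
\]
\end{thm}

We do not prove the matching lower bound. Thus the strong form of the problem, in which the whole discrete spectrum is to converge to the Plancherel measure, is not settled here. In view of the work of Phillips and Sarnak \cite{PS}, one expects it to require the congruence property in an essential way. We also do not treat non-arithmetic lattices of rank one.

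\section{Generalities}\label{sec:general}

From now on $\Gamma$ is a non-uniform irreducible arithmetic lattice in $G$, and $n=\dim G$. Constants may always depend on $G$. Except in the proof of Lemma \ref{lem:compact}, they do not depend on $\Gamma$.

\subsection{}
Let $\g=\mathfrak k\oplus\fs$ be the Cartan decomposition, $\theta$ its involution and $B$ the Killing form. We use the norm $\|Z\|^2=-B(Z,\theta Z)$ and the metric it induces on $X$, with base point $o=K$. The operator norm of $\ad Z$ is at most $\|Z\|$, and the curvature of $X$ lies in $[-1,0]$. For $x=go$ put $\|Z\|_x=\|\Ad(g^{-1})Z\|$. Then
\begin{equation}\label{eq:distort}
  \|Z\|_y\le e^{d(x,y)}\|Z\|_x .
\end{equation}

Haar measure is normalized so that $\vol(\Gamma\bs G)=\vol(M)$. We use the same notation for a function or set on $M$ and for its lifts to $X$ and to $\Gamma\bs G$. Put
\[
  \Omega_s=\{h\in G: d(o,ho)\le s\},\qquad B_r=\exp\{Z:\|Z\|<r\},
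\]
so that $B_r\subset\Omega_r$, and put
\[
  N_R(x)=\#\{\gamma\in\Gamma: d(x,\gamma x)\le R\}.
\]
Thus $M_{\le R}=\{N_R>1\}$, and the map $\Omega_s\to\Gamma\bs G$, $h\mapsto\Gamma gh$, is at most $N_{2s}(go)$-to-one.

\subsection{}
As $\Gamma$ is irreducible and non-uniform and $G$ is adjoint, $\g$ has a $\Q$-form for which $\Gamma$ consists of rational points and is commensurable with the integral points (see \cite[Ch.~5]{Mo} and \cite{Bo66}). In particular $\Gamma$ preserves a lattice in $\g$, so the characteristic polynomial of every $\Ad\gamma$ has integer coefficients.

\begin{lemma}\label{lem:zass}
There is $\eps=\eps(G)\in(0,1]$ such that the following holds for $r\le\eps$. We have $B_{r/3}B_{r/3}\subset B_r$. For $x=go$, the set
\[
  \Gamma_r(x)=\Gamma\cap gB_rg^{-1}
\]
consists of the unipotent $\gamma\in\Gamma$ with $\|\log\gamma\|_x<r$, and it generates a unipotent group.
\end{lemma}
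\begin{proof}
The first assertion follows from the Campbell--Hausdorff formula. If $\eps$ is small, the characteristic polynomial of an element of $\Gamma_\eps(x)$ is close to $(t-1)^n$, hence equal to it. The element is therefore unipotent, and its small logarithm is its nilpotent logarithm. By the theorem of Zassenhaus and Kazhdan--Margulis \cite[Theorem 8.16]{Rag}, $\Gamma_\eps(x)$ lies in a connected nilpotent group when $\eps$ is small. This group is triangularizable over $\mathbb C$, so its unipotent elements generate a unipotent group.
\end{proof}

For $r\le\eps$, let $V_r(x)$ be the Zariski closure of the group generated by $\Gamma_r(x)$. It is a connected unipotent $\Q$-subgroup, and it increases with $r$.

By a \emph{rational parabolic} we mean a proper parabolic $\Q$-subgroup $P$. We denote its unipotent radical by $U_P$, and the Lie algebra of $U_P$ by $\fu_P$. The group $\Gamma\cap U_P$ is cocompact in $U_P$. Borel and Tits \cite[\S3]{BT71} attach to every non-trivial unipotent $\Q$-subgroup $V$ a rational parabolic $P(V)$ such that
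\[
  V\subset U_{P(V)},\qquad P(\gamma V\gamma^{-1})=\gamma P(V)\gamma^{-1}\quad(\gamma\in\Gamma).
\]

\subsection{}
We shall push points by the geodesic action of Borel and Serre \cite{BS}. Fix a maximal abelian subspace $\mathfrak a\subset\fs$ and a system of simple restricted roots. For a proper subset $I$ of the simple roots, let $\fp_I=\fl_I\oplus\fu_I$ be the standard parabolic subalgebra. Let $H_I\in\mathfrak a$ be the element on which the roots in $I$ vanish and the other simple roots equal $1$. The eigenvalues of $\ad H_I$ on $\fu_I$ are at least $1$. Put $b=\max_I\|H_I\|$.

Let $P$ be a rational parabolic with Lie algebra $\fp$, and let $g\in G$. We can write $\Ad(g^{-1})\fp=\Ad(k)\fp_I$ with $k\in K$, and the element $H(P,g)=\Ad(k)H_I$ does not depend on the choice of $k$. Define
\[
  \psi_P^t(go)=g\,e^{-tH(P,g)}o,\qquad \kappa_P=\operatorname{tr}(\ad H_I|_{\fu_I}).
\]
Then $\psi_P^t$ is a flow on $X$ of speed at most $b$, and $\gamma\psi_P^t=\psi_{\gamma P\gamma^{-1}}^t\gamma$. Since $\ad H(P,g)$ is symmetric,
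\begin{equation}\label{eq:expand}
  \|Z\|_{\psi_P^t(x)}\ge e^t\|Z\|_x\qquad(Z\in\fu_P,\ t\ge0).
\end{equation}

The Jacobian of $\psi_P^t$ is the constant $e^{\kappa_Pt}$. Indeed, $P$ is transitive on $X$, and the volume of $X$ is the image of a left Haar measure of $P$. On $P$ the flow is right multiplication by $e^{-tH(P,1)}$, which multiplies left Haar measure by $e^{\kappa_Pt}$.

\subsection{}
The following truncation is defined in terms of $\Gamma$ alone, with no reference to a larger arithmetic group.

\begin{define}
Let $r_P(x)$ be the least $r$ such that $\fu_P$ is spanned, as a vector space, by elements $\log\gamma$ with $\gamma\in\Gamma\cap U_P$ and $\|\log\gamma\|_x\le r$. Put $\rho(x)=\inf_Pr_P(x)$, the infimum being over all rational parabolics. The \emph{$\eta$-core} of $M$ is $\calC_\eta=\{\rho\ge\eta\}$.
\end{define}

The function $\rho$ is positive and $\Gamma$-invariant. By \eqref{eq:distort}, $\log r_P$ and $\log\rho$ are $1$-Lipschitz. If $\eta\le1$, the complement of $\calC_\eta$ lies in $M_{\le1}$. The core itself may contain points of very small injectivity radius.

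\begin{lemma}\label{lem:compact}
$\calC_\eta$ is a compact subset of $M$.
\end{lemma}
\begin{proof}
By reduction theory \cite{Bo69}, $M$ is covered by finitely many Siegel sets. Each consists of points $x=pao$, where $p$ lies in a compact subset of a minimal rational parabolic, and $a$ lies in the identity component of a maximal $\Q$-split torus with all simple roots $\alpha(a)$ bounded below. If $P_\alpha$ is the maximal parabolic attached to $\alpha$, then $r_{P_\alpha}(x)=O(\alpha(a)^{-1})$. Hence every $\alpha(a)$ is bounded above on $\calC_\eta$.
\end{proof}

\begin{lemma}\label{lem:smallest}
Suppose $\rho(x)<r\le\eps$. Among the rational parabolics $P'$ with $r_{P'}(x)<r$ there is one whose unipotent radical contains those of all the others.
\end{lemma}
\begin{proof}
Choose a minimal rational parabolic $P_0$ with $V_r(x)\subset U_{P_0}$. If $r_{P'}(x)<r$, then $U_{P'}\subset V_r(x)\subset P_0$. The group $(P'\cap P_0)U_{P'}$ is parabolic \cite[4.4]{BT65}, and here it equals $P'\cap P_0$. By minimality, $P'\supset P_0$. The intersection $P$ of these standard parabolics has $\fu_P=\sum\fu_{P'}$, so $r_P(x)<r$.
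\end{proof}

For a smooth function $f$ on $\Gamma\bs G$, the \emph{constant term} $f_P(g)$ is the average of $f(ug)$ over $u\in(\Gamma\cap U_P)\bs U_P$. We write $|\nabla f|^2=\sum|Z_if|^2$, where the $Z_i$ form an orthonormal basis of $\g$ and act by right differentiation.

\begin{lemma}\label{lem:constant}
There is $c_1=c_1(G)\ge1$ such that, whenever $r=r_P(go)\le1/c_1$,
\[
  |f(g)-f_P(g)|\le c_1r\sup_{h\in\Omega_1}|\nabla f(gh)|.
\]
\end{lemma}
\begin{proof}
Put $x=go$. Choose $\gamma_1,\gamma_2,\ldots\in\Gamma\cap U_P$ whose logarithms span $\fu_P$ and have norm at most $r\le 1$ at $x$. Let $U^i$ be the lower central series of $U_P$. The $i$-fold commutators of the chosen elements span the vector space $U^i/U^{i+1}$, and their logarithms have norm $O(r)$ at $x$. Rounding coordinates to integers, we write any element of $U^i$ as $\gamma u e^{Y}$, with $\gamma\in\Gamma\cap U^i$, $u\in U^{i+1}$, $Y\in\fu_P$ and $\|Y\|_x=O(r)$. By induction, every element of $U_P$ has the form $\gamma e^Y$, with $\gamma\in\Gamma\cap U_P$ and $\|Y\|_x\le c_1r$. Thus $f_P(g)$ is an average of values $f(ge^Z)$ with $\|Z\|\le c_1r\le1$, and the estimate follows.
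\end{proof}

\section{Short elements in the core}\label{sec:count}

The function $N_R$ is unbounded on $M$, and its supremum on the core cannot in general be bounded independently of $\Gamma$. We show that its integral over the core is nevertheless under control.

\begin{thm}\label{thm:count}
For all $\eta>0$ and $R\ge1$ there is $C=C(G,\eta,R)$ such that
\[
  \int_{\calC_\eta}(N_R-1)\le C\vol(M_{\le R}).
\]
\end{thm}

\subsection{The effect of one push}
The flow $\psi_P^t$ multiplies volume by $e^{\kappa_Pt}$. The next lemma says that it loses short elements at a strictly smaller rate, provided that they miss one direction of $\fu_P$.

\begin{lemma}\label{lem:loss}
There is $c_0=c_0(G)$ with the following property. Let $\eta\le\eps$. Suppose that $\Gamma_\eta(x)\subset U_P$, and that $\log\Gamma_\eta(x)$ does not span $\fu_P$. Then for $t\ge0$,
\[
  |\Gamma_\eta(x)|\le c_0\,e^{(\kappa_P-1)t}\,|\Gamma_\eta(\psi_P^tx)|.
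\]
\end{lemma}
\begin{proof}
After conjugating $\Gamma$ and $P$ we may assume $x=o$. Put $H=H(P,1)$ and $l=\dim\fu_P$. Lebesgue measure on $\fu_P$ gives a Haar measure on $U_P$. The symmetric set
\[
  Q=e^{-tH}(B_{\eta/3}\cap U_P)e^{tH}
\]
has measure $e^{-\kappa_Pt}\eta^l$ times a positive constant depending only on $l$.

Consider the translates $\gamma Q$ with $\gamma\in\Gamma_\eta(o)$. If $\gamma Q$ meets $\gamma'Q$, then $\gamma^{-1}\gamma'$ lies in $\Gamma\cap e^{-tH}B_\eta e^{tH}=\Gamma_\eta(\psi_P^to)$. So no point is covered more than $|\Gamma_\eta(\psi_P^to)|$ times.

For $q\in Q$ we have $\|\log q\|\le e^{-t}\eta$, and therefore $\|\log(\gamma q)-\log\gamma\|=O(e^{-t}\eta)$. The vectors $\log\gamma$ have norm less than $\eta$ and lie in a hyperplane of $\fu_P$. Hence the union of the translates has measure $O(e^{-t}\eta^l)$. Comparing this with the sum of their measures proves the lemma.
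\end{proof}

\subsection{Pushing towards the thick part}
We now choose a direction at each point, in such a way that few points are pushed to the same place. The resulting inequality is close in spirit to the contraction inequalities of Eskin and Margulis \cite{EM}, but we need it for the number of short elements itself, and not for a small power of it.

\begin{prop}\label{prop:push}
There is $\eta_0=\eta_0(G)\in(0,\eps]$ such that the following holds for $\eta\le\eta_0$. Put $\Phi(x)=|\Gamma_\eta(x)|$ and $S=\{x\in\calC_\eta:\Phi(x)>1\}\subset M$. Then
\[
  \int_S\Phi\le\vol(M_{\le1}).
\]
\end{prop}
\begin{proof}
Fix $t>0$ with $c_0e^{-t}\le1/(2n+2)$. Put $\Lambda=e^{bt}$ and $\eta_0=\eps\Lambda^{-2n-3}$. The radii $r_i=\Lambda^{2i+1}\eta$, for $0\le i\le n+1$, are all at most $\eps$.

\smallskip\noindent{\bf Step 1.} We define the push. Let $x\in X$ lie over $S$. The groups $V_{r_i}(x)$ are non-trivial, connected and increasing. For dimension reasons there is $i\le n$ with $V_{r_i}(x)=V_{r_{i+1}}(x)$. Take the least such $i$, and put
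\[
  P_x=P(V_{r_i}(x)),\qquad\Psi(x)=\psi^t_{P_x}(x).
\]
The map $\Psi$ is Borel and $\Gamma$-equivariant. On each of countably many pieces it is the restriction of a diffeomorphism, with Jacobian $\operatorname{Jac}(x)=e^{\kappa_{P_x}t}$. We have $\Gamma_\eta(x)\subset\Gamma_{r_0}(x)\subset U_{P_x}$. Since $x$ is in the core, $\log\Gamma_\eta(x)$ does not span $\fu_{P_x}$. By Lemma \ref{lem:loss},
\begin{equation}\label{eq:gain}
  (2n+2)\,\Phi(x)\le\operatorname{Jac}(x)\,\Phi(\Psi x).
\end{equation}

\smallskip\noindent{\bf Step 2.} The map $\Psi$ is at most $(n+1)$-to-one. Indeed, let $y=\Psi(x)$. By \eqref{eq:distort},
\[
  \Gamma_{r_i}(x)\subset\Gamma_{\Lambda r_i}(y)\subset\Gamma_{r_{i+1}}(x),
\]
so $V_{r_i}(x)=V_{\Lambda r_i}(y)$. Thus $y$ and $i$ determine $P_x$, and hence also $x=\psi_{P_x}^{-t}(y)$.

\smallskip\noindent{\bf Step 3.} We have $\Psi(S)\subset\calC_\eta\cap M_{\le1}$. The point $y=\Psi(x)$ lies over $M_{\le1}$ because $V_{\Lambda r_i}(y)$ is non-trivial. Suppose that it is not in the core. Then some $\fu_{P'}$ is spanned by logarithms of elements of $\Gamma_\eta(y)$. These elements belong to $\Gamma_{r_0}(x)$, hence to $U_{P_x}$. By \eqref{eq:expand} they are shorter at $x$ than at $y$. So $r_{P'}(x)<\eta$, which is impossible as $x$ is in the core.

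\smallskip\noindent{\bf Step 4.} Integrate \eqref{eq:gain} over a fundamental domain and change variables. By equivariance and Step 2,
\[
  (2n+2)\int_S\Phi\le\int_M\Phi(y)\,\#\Psi^{-1}(y)\,dy\le(n+1)\int_{\Psi(S)}\Phi ,
\]
where preimages are counted in $X$. Since $\Phi=1$ on $\calC_\eta\smallsetminus S$, Step 3 gives
\[
  2\int_S\Phi\le\int_S\Phi+\vol(M_{\le1}).
\]
The integral is finite by Lemma \ref{lem:compact}, so we may subtract it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
The core grows as $\eta$ decreases, so assume $\eta\le\eta_0$. Cover $\Omega_R$ by $C'=C'(\eta,R)$ left translates of $B_{\eta/3}$. Each translate contains at most $\Phi(go)$ elements of $g^{-1}\Gamma g$, so $N_R\le C'\Phi$. As $N_R-1$ vanishes outside $M_{\le R}$,
\[
  \int_{\calC_\eta}(N_R-1)\le C'\Big(\vol(M_{\le R})+\int_S\Phi\Big)\le2C'\vol(M_{\le R}).\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:limit}}\label{sec:proofs}

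\subsection{The upper bound}
Fix $\pi$, and a unit vector $v$ in one of its $K$-isotypic components. The space
\[
  \calF=\{Tv: T\in\Hom_G(\pi,L^2(\Gamma\bs G))\}
\]
consists of smooth functions and has dimension $m(\pi,\Gamma)$. In this subsection constants may also depend on $\pi$ and $v$. We start with a form of the matrix coefficient argument of \cite{DW}.

\begin{lemma}\label{lem:reproduce}
For every $s>0$ and every $K$-finite vector $u$ there is a bounded function $\varphi_{s,u}$, supported in $\Omega_s$, with $\pi(\varphi_{s,u})v=u$. Moreover, $\|\varphi_{s,v}\|_2^2\to d(\pi)$ as $s\to\infty$.
\end{lemma}
\begin{proof}
The operator $A_su=\int_{\Omega_s}\langle u,\pi(h)v\rangle\,\pi(h)v\,dh$ commutes with $K$, so it preserves the isotypic components, which are finite-dimensional. It is positive definite on each, since $\pi$ is irreducible and its $K$-finite matrix coefficients are analytic. Put
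\[
  \varphi_{s,u}(h)=\mathbf 1_{\Omega_s}(h)\,\langle A_s^{-1}u,\pi(h)v\rangle .
\]
Then $\pi(\varphi_{s,u})v=u$ and $\|\varphi_{s,v}\|_2^2=\langle A_s^{-1}v,v\rangle$. If $\pi$ is in the discrete series, Schur orthogonality shows that $A_s$ tends to the scalar $d(\pi)^{-1}$ on each component. Otherwise no non-zero matrix coefficient is square integrable, and $\langle A_su,u\rangle$ increases to infinity for every $u\ne0$. By compactness it does so uniformly on the unit sphere of a component, so $A_s^{-1}v\to0$.
\end{proof}

Write $\|f\|_{g,s}^2=\int_{\Omega_s}|f(gh)|^2dh$. For $f=Tv$ we have $Tu(g)=\int\varphi_{s,u}(h)f(gh)\,dh$. Taking $u=v$ and $u=Z_iv$, we obtain for all $f\in\calF$
\begin{equation}\label{eq:local}
  |f(g)|\le\|\varphi_{s,v}\|_2\,\|f\|_{g,s},\qquad|\nabla f(g)|\le C\|f\|_{g,1}.
\end{equation}
Together with Lemma \ref{lem:constant} this gives
\begin{equation}\label{eq:approx}
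  |f(g)-f_P(g)|\le C\,r_P(go)\,\|f\|_{g,2}\qquad\text{if }r_P(go)\le1/c_1.
\end{equation}

Constant terms satisfy a differential equation, as in Harish-Chandra's proof that spaces of automorphic forms are finite-dimensional \cite[Ch.~I]{HC}. We record that the equation does not depend on the lattice.

\begin{lemma}\label{lem:ode}
There is $C$ such that for all $f\in\calF$, $g\in G$ and rational parabolics $P$,
\[
  |f_P(g)|\le C\max_{2\le t\le3}\big|f_P(ge^{-tH(P,g)})\big| .
\]
\end{lemma}
\begin{proof}
Let $\mathcal V$ be the module of $K$-finite vectors, and let $\mathcal Z(\cdot)$ denote the center of the complexified enveloping algebra $\mathcal U(\cdot)$. The Harish-Chandra homomorphism $\sigma:\mathcal Z(\g)\to\mathcal Z(\fl_I)$ satisfies $z-\sigma(z)\in\fu_I\,\mathcal U(\g)$, and $\mathcal Z(\fl_I)$ is a finite module over its image. Now $H_I\in\mathcal Z(\fl_I)$, and $\mathcal Z(\g)$ acts on $\mathcal V$ by scalars. Hence there is a non-zero polynomial $p$ with $p(H_I)\mathcal V\subset\fu_I\mathcal V$. We may take the same $p$ for all $I$.

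Put $H=H(P,g)$ and $\fu=\Ad(g^{-1})\fu_P$. Conjugating by $K$, we get $p(H)\mathcal V\subset\fu\mathcal V$. Write $f=Tv$. For every $t$, the functional $u\mapsto(Tu)_P(ge^{tH})$ vanishes on $\fu\mathcal V$, because constant terms are left $U_P$-invariant. Thus $y(t)=f_P(ge^{tH})$ satisfies $p(d/dt)y=0$. The solutions of this equation form a finite-dimensional space of analytic functions, on which the maximum of $|y|$ over $[-3,-2]$ is a norm.
\end{proof}

\begin{prop}\label{prop:double}
There are $\eta\in(0,\eps]$ and $C$ such that every $f\in\calF$ satisfies
\[
  \int_{\calC_\eta\Omega_1}|f|^2\le C\int_{\calC_\eta}|f|^2,
\]
the integrals being taken in $\Gamma\bs G$. If $f$ vanishes on $\calC_\eta$, then $f=0$.
\end{prop}
\begin{proof}
Put $s_0=3b+2$ and $L=e^{s_0}$. We assume $L^2\eta\le\min(\eps,1/c_1)$, and use the weight
\[
  w=\min(1,\rho/\eta)^k .
\]
The numbers $k$ and $\eta$ will be chosen at the end. Until then, no constant depends on them.

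Let $g\notin\calC_\eta$. Let $P$ be the parabolic given by Lemma \ref{lem:smallest} for $x=go$ and $r=L\eta$, and put $H=H(P,g)$. For $0\le t\le3$ we have $r_P(ge^{-tH}o)\le L^2\eta$. We use \eqref{eq:approx} to pass from $f$ to $f_P$, apply Lemma \ref{lem:ode}, and pass back to $f$. With \eqref{eq:local}, this gives $t\in[2,3]$ such that
\begin{equation}\label{eq:step}
  |f(g)|^2\le C\|f\|^2_{ge^{-tH},1}+C\eta^2\|f\|^2_{g,s_0}.
\end{equation}

We claim that every $g'\in ge^{-tH}\Omega_1$ either lies in $\calC_\eta$ or has $\rho(g')\ge2\rho(g)$. Indeed, suppose that $r_{P'}(g'o)<\eta$. Then $r_{P'}(go)<L\eta$, so $U_{P'}\subset U_P$. By \eqref{eq:expand} and \eqref{eq:distort},
\[
  r_{P'}(g'o)\ge e^{t-1}r_{P'}(go)\ge2\rho(g),
\]
which proves the claim. Consequently $w(g)\le\mathbf 1_{\calC_\eta}(g')+2^{-k}w(g')$ for these $g'$.

We also have $w(g)\le L^kw(gh)$ for all $h\in\Omega_{s_0}$. Multiplying \eqref{eq:step} by $w(g)$, we obtain
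\[
  w(g)|f(g)|^2\le C\int_{\Omega_{s_0}}\Big(\mathbf 1_{\calC_\eta}+(2^{-k}+\eta^2L^k)\,w\Big)(gh)\,|f(gh)|^2\,dh .
\]
Integrate over the complement of the core, using the right invariance of the measure on $\Gamma\bs G$, and add the integral over the core. The result is
\[
  \int_{\Gamma\bs G}w|f|^2\le C_1\int_{\calC_\eta}|f|^2+C_1(2^{-k}+\eta^2L^k)\int_{\Gamma\bs G}w|f|^2 .
\]
Choose $k$, and then $\eta$, so that the last coefficient is at most $1/2$. Since $f\in L^2$ and $w\le1$, it follows that $\int w|f|^2\le2C_1\int_{\calC_\eta}|f|^2$. Finally, $w>0$ everywhere and $w\ge e^{-k}$ on $\calC_\eta\Omega_1$.
\end{proof}

\begin{prop}\label{prop:upper}
For every $\delta>0$ there are $R$ and $C$ such that
\[
  m(\pi,\Gamma)\le(d(\pi)+\delta)\vol(M)+C\vol(M_{\le R}).
\]
\end{prop}
\begin{proof}
Take $\eta$ from Proposition \ref{prop:double}, and give $\calF$ the inner product of $L^2(\calC_\eta)$. Choose $s\ge1$ with $\|\varphi_{s,v}\|_2^2\le d(\pi)+\delta$, and put $R=2s+1$. Let $f_1,\dots,f_l\in\calF$ be orthonormal, and put $D(g)=\sum|f_i(g)|^2$. Then $l=\int_{\calC_\eta}D$, and $D(g)$ is the maximum of $|f(g)|^2$ over the unit vectors $f$ in their span.

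If $g\notin M_{\le R}$, then $g\Omega_s$ embeds in $\Gamma\bs G$. Its image avoids $M_{\le1}$, and so lies in the core. By \eqref{eq:local}, $D(g)\le d(\pi)+\delta$.

For any $g\in\calC_\eta$ and any unit vector $f$, \eqref{eq:local} and Proposition \ref{prop:double} give
\[
  |f(g)|^2\le C\,N_2(go)\int_{\calC_\eta\Omega_1}|f|^2\le C'N_R(go).
\]
On $M_{\le R}$ we have $N_R\le2(N_R-1)$. Therefore
\[
  l\le(d(\pi)+\delta)\vol(M)+2C'\int_{\calC_\eta}(N_R-1),
\]
and we conclude by Theorem \ref{thm:count}.
\end{proof}

\subsection{The lower bound}
As in \cite{DW,RS,Sav}, we turn upper bounds into lower bounds by means of an Euler characteristic. We compute it on a compact piece of the thick part, so that neither the cusps nor the torsion enter.

Let $\pi_0$ be in the discrete series, and write $\dim X=2q$. We need the following standard facts \cite[Ch.~I, II]{BW}. There is a finite-dimensional irreducible representation $F$ of $G$ with $H^q(\g,K;\pi_0\otimes F)\ne0$. The total dimension
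\[
  c(\pi)=\dim H^*(\g,K;\pi\otimes F)
\]
is finite, and it is non-zero only for $\pi$ in a finite set $\Pi$ of irreducible unitary representations. If $\pi$ is in the discrete series, this cohomology is concentrated in degree $q$.

Let $\calH^i$ be the space of closed and coclosed $L^2$ forms of degree $i$ on $M$, with values in the flat bundle defined by $F$, for the usual admissible metric. Matsushima's formula, in the form given by Borel and Garland \cite{BG}, reads
\begin{equation}\label{eq:matsushima}
  \dim\calH^i=\sum_{\pi\in\Pi}m(\pi,\Gamma)\dim H^i(\g,K;\pi\otimes F).
\end{equation}

Write the Euler form of $X$ as $e_X\,d\!\vol$. Formula \eqref{eq:matsushima} also holds for a torsion-free uniform lattice, and there its alternating sum is $e_X\dim F$ times the covolume. Passing to the limit along a tower of such lattices, where \eqref{eq:lm} is known by \cite{DW}, we get
\begin{equation}\label{eq:degrees}
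  \sum_{\pi\in\Pi}c(\pi)d(\pi)=|e_X|\dim F .
\end{equation}

We also use the chopping theorem of Cheeger and Gromov \cite[Theorem 0.1]{CG}. Let $Y$ be a compact subset of a complete manifold with sectional curvature in $[-1,1]$, and let $Y^+$ be its $1$-neighborhood. Then there is a compact domain $W$ with smooth boundary, such that $Y\subset W\subset Y^+$ and
\[
  \|\mathrm{II}_{\partial W}\|\le c,\qquad\vol(\partial W)\le c\cdot\vol(Y^+\smallsetminus Y).
\]
Here $c$ depends only on the dimension, and $W$ can be taken invariant under the isometries that preserve $Y$.

\begin{prop}\label{prop:lower}
There is $C=C(G,F)$ such that
\[
  \sum_i\dim\calH^i\ge|e_X|\dim F\cdot\vol(M)-C\vol(M_{\le4}).
\]
\end{prop}
\begin{proof}
Put $\tau=\vol(M_{\le4})$, and let $Y$ be the closure of $M\smallsetminus M_{\le4}$. It is compact, and we may assume that it is non-empty. Its $1$-neighborhood contains no singular points, and the injectivity radius there is at least $1$. Apply the chopping theorem equivariantly in a finite regular manifold cover of $M$. We obtain a smooth compact domain $W\subset M$, with $Y\subset W\subset Y^+$, whose boundary has bounded second fundamental form and volume $O(\tau)$. By the Gauss--Bonnet--Chern formula,
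\[
  \chi(W)=e_X\vol(M)+O(\tau).
\]

The closed manifold $\partial W$ has bounded curvature. Its closed geodesics have bounded geodesic curvature in $M$, so their lengths are bounded below. Hence its injectivity radius is bounded below, and it has a good cover by small balls whose nerve has $O(\tau)$ simplices. Thus $\dim H^*(\partial W;F)=O(\tau)$. Let $k_i$ be the rank of $H^i(W,\partial W;F)\to H^i(W;F)$. By the exact sequence of the pair,
\[
  \sum_ik_i\ge\dim H^*(W;F)-O(\tau)\ge|\chi(W)|\dim F-O(\tau).
\]

It remains to show that $k_i\le\dim\calH^i$ (cf.\ \cite{An}). Let $\alpha$ be a closed $F$-valued $i$-form with compact support in the interior of $W$, and suppose that its orthogonal projection to $\calH^i$ vanishes. By the Hodge--Kodaira decomposition, $\alpha$ is an $L^2$ limit of forms $d\beta_j$ with $\beta_j$ compactly supported in $M$. Hence $\int\alpha\wedge\omega=0$ for every closed $F^*$-valued form $\omega$ with compact support in the interior of $W$. By Poincar\'e duality, $\alpha$ is zero in $H^i(W;F)$. The inequality follows.
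\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is Proposition \ref{prop:upper}, and the lower bound is trivial outside the discrete series. For $\pi_0$ as above, Proposition \ref{prop:lower}, \eqref{eq:matsushima} and \eqref{eq:degrees} give
\[
  \sum_{\pi\in\Pi}c(\pi)\big(m(\pi,\Gamma)-d(\pi)\vol(M)\big)\ge-C\vol(M_{\le4}).
\]
Apply Proposition \ref{prop:upper} to each $\pi\in\Pi$ other than $\pi_0$, with $\delta/\sum_\Pi c(\pi)$ in place of $\delta$. Since $c(\pi_0)\ge1$, we get
\[
  m(\pi_0,\Gamma)-d(\pi_0)\vol(M)\ge-\delta\vol(M)-C'\vol(M_{\le R})
\]
for suitable $R$ and $C'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Divide the inequality of Theorem \ref{thm:main} by the volume, let $j\to\infty$, and then let $\delta\to0$. Pairwise non-conjugate irreducible lattices Benjamini--Schramm converge to $X$ in case (1) by \cite[Theorem A]{FHR}, and in case (2) by \cite[Theorem 1.5]{7s}.
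\end{proof}

\section{Cuspidal eigenvalues}\label{sec:eigen}

For cusp forms the differential equation is not needed, since Lemma \ref{lem:constant} already shows that they have little mass outside the core. This lets us treat different eigenvalues together.

\begin{proof}[Proof of Theorem \ref{thm:eigen}]
Fix $0<\delta'<1/2$. Let $f_1,\dots,f_l$ be cuspidal eigenfunctions, orthonormal in $L^2(M)$, with eigenvalues $\lambda_i\in J$. Their constant terms vanish. By Lemma \ref{lem:constant} and interior elliptic estimates on $X$, for small $\eta$ and $g\notin\calC_\eta$ we have
\[
  |f_i(g)|\le C\eta\,\|f_i\|_{g,2},
\]
with $C=C(J)$. Squaring and integrating, we find $\eta=\eta(J,\delta')$ such that $\int_{\calC_\eta}|f_i|^2\ge1-\delta'$ for every $i$.

Choose an even real function $h$, with smooth compactly supported Fourier transform, such that
\[
  h(\sqrt\lambda)\ge1\ \text{ on }J\cap[0,\infty),\qquad\int h(\sqrt\lambda)^2\,d\mu(\lambda)\le\mu(J)+\delta'.
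\]
This is possible because such functions are dense among the even Schwartz functions, and $\mu$ has polynomial growth. By finite propagation speed, $h(\sqrt\Delta)$ is given by a bi-$K$-invariant function $\varphi$ supported in some $\Omega_s$ with $s\ge1$, and $\|\varphi\|_2^2\le\mu(J)+\delta'$.

The integral of $f_i$ against $g'\mapsto\sum_\gamma\varphi(g^{-1}\gamma g')$ is $h(\sqrt{\lambda_i})f_i(g)$. At most $N_{2s}(go)$ terms of this sum are non-zero at any $g'$. The inequalities of Bessel and Cauchy--Schwarz therefore give
\[
  \sum_i|f_i(g)|^2\le N_{2s}(go)\,\|\varphi\|_2^2 .
\]
Integrating over the core and using Theorem \ref{thm:count}, we get
\[
  (1-\delta')\,l\le(\mu(J)+\delta')\big(\vol(M)+C\vol(M_{\le2s})\big).
\]
The theorem follows by taking $\delta'$ small.
\end{proof}

\end{document}
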